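\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6.0in,8.6in},centering]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\mm}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\di}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Cheeger and Buser inequalities for the volume spectrum]{Dimension-free Cheeger and Buser inequalities for the volume spectrum}
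\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine Gromov's volume spectrum $(\omega_k)_{k\ge1}$ up to universal constants, for all $k$ and in all dimensions, for two classes of $\RCD(0,\infty)$ spaces. We prove that every isotropic convex body, and more generally every isotropic log-concave measure on $\R^n$, has the same widths as the cube up to a universal factor, and we give their explicit order. This extends the Kannan--Lov\'asz--Simonovits theorem ($k=1$) and the slicing theorem ($k\to\infty$), which we use, to the whole spectrum. We also prove that $\omega_k\asymp\sqrt{\lambda_k}$ on every compact normal homogeneous space, in particular on every compact symmetric space. The upper bounds rest on a Cheeger-type inequality for widths, valid on $\RCD$ spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\di,\mm)$ be a complete and separable metric space with a Borel probability measure. The \emph{perimeter} of a Borel set $E\subset X$ is
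\[
\Per(E):=\inf\Big\{\liminf_{i\to\infty}\int_X\mathrm{lip}(f_i)\dd\mm:\ f_i\in\mathsf{Lip}_{loc}(X),\ f_i\to\chi_E\text{ in }L^1(X,\mm)\Big\},
\]
and the \emph{Cheeger constant} $h(X)$ is the infimum of $\Per(E)/\mm(E)$ over the sets with $0<\mm(E)\le1/2$. We write $0=\lambda_0\le\lambda_1\le\dots$ for the variational eigenvalues of the Laplacian. Manifolds and convex bodies always carry their normalized volume, so that $\Per$ is the usual relative perimeter divided by the total volume. The letters $c,C$ denote positive \emph{universal} constants which may change from line to line, and $A\asymp B$ means $cA\le B\le CA$.

The inequalities of Cheeger \cite{Ch} and Buser \cite{Bu}, the latter in the dimension-free form of Ledoux \cite{Le}, give
\begin{equation}\label{eq:CB}
h(X)\asymp\sqrt{\lambda_1}
\end{equation}
when the Ricci curvature is nonnegative. De Ponti and Mondino \cite{DM} extended \eqref{eq:CB} to $\RCD(0,\infty)$ spaces, and with Semola \cite{DMS} they studied the equality cases. The best constant in Buser's inequality for closed manifolds with $\mathrm{Ric}\ge0$ was found in \cite{SB}.

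Gromov \cite{Gr1,Gr2} introduced a sequence of invariants which is to the perimeter what the sequence $(\lambda_k)$ is to the Dirichlet energy. The \emph{$k$-width} is
\[
\omega_k(X):=\inf\Big\{\sup_{z}\Per(E_z):\ (E_z)_{z}\text{ is a $k$-sweepout of }X\Big\}.
\]
The model $k$-sweepout is a continuous family of sets indexed by the sphere $\mathbb S^k$ with $E_{-z}=X\setminus E_z$, see Definition \ref{def:sweep}. The sequence $(\omega_k)$ is called the \emph{volume spectrum}. We also consider the cost of the ham sandwich theorem,
\[
b_k(X):=\sup_{f_1,\dots,f_k\in L^2(X,\mm)}\inf\Big\{\Per(E):\ \int_Ef_i\dd\mm=\int_{X\setminus E}f_i\dd\mm\ \text{ for all }i\Big\}.
\]
One has $h(X)/2\le b_k(X)\le\omega_k(X)$.

On a fixed compact $n$-manifold $\omega_k$ grows like $k^{1/n}$, by the work of Gromov and Guth \cite{Gu}. Liokumovich, Marques and Neves \cite{LMN} proved the Weyl law, which in our normalization reads
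\begin{equation}\label{eq:Weyl}
\lim_{k\to\infty}k^{-1/n}\omega_k(X)=a(n)\,\mathrm{vol}(X)^{-1/n}.
\end{equation}
These facts are central to the min-max theory of minimal hypersurfaces \cite{MN}. Upper bounds under a lower Ricci bound are due to Glynn-Adey and Liokumovich \cite{GL}, and Chodosh and Mantoulidis \cite{CM} computed all the widths of $\mathbb S^2$. In the general estimates the constants depend at least on $n$, in contrast with \eqref{eq:CB}.

\medskip

Our first aim is to determine the volume spectrum of convex bodies uniformly in the dimension. A log-concave probability measure $\mu$ on $\R^n$ is \emph{isotropic} if it is centred and has identity covariance. Every convex body has an affine image whose uniform measure is isotropic. For such measures the two ends of the spectrum are understood thanks to two recent theorems. The first is the bound $h\ge c$ conjectured by Kannan, Lov\'asz and Simonovits \cite{KLS}, for which we refer to \cite{BKL,BaKa}; it gives $\omega_1\ge c$. The second is the solution of Bourgain's slicing problem by Klartag and Lehec \cite{KL}, building on work of Guan. By \eqref{eq:Weyl}, it says exactly that all isotropic convex bodies in $\R^n$ have comparable widths in the limit $k\to\infty$.

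We prove that they have comparable widths for every $k$. For $n,k\ge1$ put $\ell:=\log(k+1)$ and
\[
w(n,k):=\begin{cases}
1+\sqrt{\dfrac{\ell}{\log(en/\ell)}}&\text{if }\ell\le n,\\[3mm]
\sqrt n\;k^{1/n}&\text{if }\ell>n.
\end{cases}
\]

\begin{theorem}\label{thm:convex}
Let $\mu$ be an isotropic log-concave measure on $\R^n$. Then
\[
b_k(\mu)\asymp\omega_k(\mu)\asymp w(n,k)\qquad\text{for every }k\ge1 .
\]
\end{theorem}

For instance, if $n\ge2$ and $1\le D\le\sqrt n$, any $n^D$ functions on an isotropic convex body can be bisected simultaneously by a set of perimeter at most $C\sqrt D$, and this order is optimal in every such body. To our knowledge, the order of $\omega_k$ for all pairs $(n,k)$ was not known even for the cube.

\medskip

Our second aim is to extend \eqref{eq:CB} itself to all $k$. This is impossible on general $\RCD(0,\infty)$ spaces (Example \ref{ex:line}), but it can be done in the presence of symmetry. A \emph{normal homogeneous space} is a quotient $G/H$ of positive dimension, with $G$ a compact connected Lie group, endowed with the metric induced by a bi-invariant metric of $G$. All compact symmetric spaces, including flat tori, are of this kind.

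\begin{theorem}\label{thm:hom}
Let $X$ be a normal homogeneous space. Then
\[
\tfrac14\sqrt{\lambda_k}\le b_k(X)\le\omega_k(X)\le C\sqrt{\lambda_k}\qquad\text{for every }k\ge1 .
\]
\end{theorem}

Cheeger's inequality turns one function of small energy into one set of small perimeter. The upper bounds in both theorems come from the following counterpart for sweepouts. For a sequence $\Phi=(\varphi_l)_l$ of Sobolev functions, seen as a map into $\ell^2$, we write $|\nabla\Phi|^2:=\sum_l|\nabla\varphi_l|^2$.

\begin{theorem}[Cheeger's inequality for widths]\label{thm:cheeger}
Let $(X,\di,\mm)$ be an $\RCD(K,\infty)$ probability space, $K\in\R$, and let $k\ge1$, $L>0$. Assume that for every integer $j\ge0$ there are a map $\Phi_j:X\to\ell^2$ with components in $W^{1,2}(X,\di,\mm)$ and a Borel set $S_j\subset X$ such that
\begin{itemize}
\item[(a)] $|\Phi_j|\le1$ on $X$, $|\Phi_j|=1$ on $S_j$, and $\mm(X\setminus S_j)\le8^{-j}$;
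\item[(b)] $\int_{S_j}\langle\Phi_j,v\rangle^2\dd\mm\le 8^{-j}k^{-1}|v|^2$ for every $v\in\ell^2$;
\item[(c)] $\int_X|\nabla\Phi_j|^2\dd\mm\le2^{j/2}L^2$.
\end{itemize}
Then $\omega_k(X)\le CL$.
\end{theorem}

We end the introduction with the main ideas and their sources. A single random wave has a nodal set of the expected size \cite{Be}, but a sweepout requires a bound for \emph{every} member of a $k$-parameter family. In Theorem \ref{thm:cheeger} we obtain it by superposing random waves of all scales, so that a smoothed nodal area evolves almost as a martingale. Its increments are controlled uniformly by a net argument as in V.~Milman's proof of Dvoretzky's theorem.

The lower bounds start from Ledoux's heat flow proof of Buser's inequality and from Gromov's use of the Borsuk--Ulam theorem. For Theorem \ref{thm:convex} one cannot then count eigenvalues, since for the exponential measure all the $\lambda_k$ with $k\ge1$ are equal. We show instead that Langevin diffusions driven by the same noise merge in logarithmic time, and we deduce a bound on the number of almost orthogonal bounded Lipschitz functions. The closest work here is that of Bizeul and Klartag \cite{BK} on the metric entropy of Lipschitz functions under log-concave measures. Their lower bound by random polynomials is related to the maps used in Section \ref{ss:upper}.

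\section{Preliminaries}

\subsection{Curvature bounds and heat flow}
We refer to \cite{AGS} and \cite[Section 2]{DMS} for $\RCD(K,\infty)$ spaces. On these spaces $f\mapsto\int|\nabla f|^2\dd\mm$ is a quadratic form. If $f_i\in W^{1,2}$ and $f_i\to\chi_E$ in $L^1$, then
\begin{equation}\label{eq:lsc}
\Per(E)\le\liminf_{i\to\infty}\int_X|\nabla f_i|\dd\mm .
\end{equation}
Normal homogeneous spaces, and log-concave measures on their supports, are $\RCD(0,\infty)$.

Let $H_t=e^{t\Delta}$ be the heat flow of an $\RCD(0,\infty)$ probability space, and put $u_E:=\chi_E-\chi_{X\setminus E}$. By \cite{DM} (see also \cite[Sections 2.1 and 3]{DMS}),
\begin{equation}\label{eq:heat}
\mathrm{Lip}(H_tf)\le\frac{\|f\|_\infty}{\sqrt{\pi t}},\qquad
1-\int_Xu_E\,H_tu_E\dd\mm\le4\sqrt{\frac t\pi}\;\Per(E).
\end{equation}
For smooth log-concave measures we also use Wang's Harnack inequality \cite{Wa}: if $0\le f\le1$, then
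\begin{equation}\label{eq:harnack}
H_tf(y')\ge\big(H_tf(y)\big)^2\,e^{-|y-y'|^2/(2t)} .
\end{equation}

Finally, let $F$ be a functional of a standard Gaussian sequence, or of a Brownian path, which is $\sigma$-Lipschitz along the Cameron--Martin space. The Gaussian concentration inequality \cite{Le2} states that
\begin{equation}\label{eq:conc}
\PP(F\ge\E F+r)\le e^{-r^2/(2\sigma^2)}\qquad\text{for }r>0 .
\end{equation}

\subsection{Sweepouts and Buser's inequality}
Sets are identified up to null sets and carry the $L^1$ topology.

\begin{definition}\label{def:sweep}
Let $Z$ be a finite complex with a free involution $z\mapsto-z$, such that the class $\alpha\in H^1(Z/\pm;\mathbb Z_2)$ of the double cover satisfies $\alpha^k\ne0$. A \emph{$k$-sweepout} is a continuous family of sets $(E_z)_{z\in Z}$ with $E_{-z}=X\setminus E_z$.
\end{definition}

On a manifold, the boundaries $\partial E_z$ form a $k$-sweepout by mod $2$ cycles in the flat topology, as in \cite{Gu}. An odd continuous map $Z\to\R^k$ must vanish somewhere, since otherwise $\alpha$ would be pulled back from $\mathbb{RP}^{k-1}$. Applying this to $z\mapsto(\int u_{E_z}f_i\dd\mm)_{i\le k}$ gives $b_k\le\omega_k$.

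\begin{lemma}\label{lem:buser}
Let $(X,\di,\mm)$ be an $\RCD(0,\infty)$ probability space. If $k=1$, or if the spectrum is discrete, then $b_k(X)\ge\frac14\sqrt{\lambda_k}$.
\end{lemma}

\begin{proof}
We may assume $\lambda_k>0$. Let $f_1,\dots,f_k$ be orthonormal eigenfunctions for $\lambda_0,\dots,\lambda_{k-1}$. If $u_E$ is orthogonal to them, then $\int u_EH_tu_E\dd\mm\le e^{-\lambda_kt}$. Now use \eqref{eq:heat} with $t=1/\lambda_k$, and note that $(1-e^{-1})\sqrt\pi>1$.
\end{proof}

\subsection{Log-concave measures}\label{ss:lc}
Let $\mu=\rho\dd x$ be isotropic and log-concave on $\R^n$. We use the Kannan--Lov\'asz--Simonovits theorem \cite[Theorem 1.1]{BKL} in the form
\begin{equation}\label{eq:KLS}
\mathrm{Var}_\mu(f)\le C\int|\nabla f|^2\dd\mu\qquad\text{for }f\in W^{1,2}(\mu),
\end{equation}
and the slicing theorem \cite{KL} in the form
\begin{equation}\label{eq:slicing}
\|\rho\|_\infty\le C^n .
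\end{equation}
See \cite{BGVV} for the equivalence of \eqref{eq:slicing} with the statement for convex bodies.

We call $\mu$ \emph{regular} if $\rho=e^{-V}$ with $V$ smooth and $\nabla^2V$ bounded. Every $\mu$ is a weak limit of regular isotropic log-concave measures, obtained by convolving with a small Gaussian and rescaling. For regular $\mu$ and a Brownian motion $W$, let $\phi_t(x)$ solve
\[
\phi_t(x)=x-\int_0^t\nabla V(\phi_s(x))\dd s+\sqrt2\,W_t .
\]
Thus $H_tf(x)=\E f(\phi_t(x))$. Since $\nabla V$ is monotone, $\phi_t(x)$ is $1$-Lipschitz in $x$ and $\sqrt{2t}$-Lipschitz in $W$ along the Cameron--Martin space. We denote by
\[
m_t:=\int\phi_t(x)\dd\mu(x)
\]
the random barycentre, which depends on $W$ only and has mean zero.

The next lemma says that $\phi_t$ maps most of the space close to $m_t$. Its proof uses the Witten Laplacian on vector fields, in the spirit of Helffer and Sj\"ostrand \cite{HS}.

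\begin{lemma}\label{lem:sync}
If $\mu$ is regular, then $\displaystyle\E\int|\phi_t-m_t|^2\dd\mu\le Cne^{-ct}$ for every $t>0$.
\end{lemma}

\begin{proof}
Put $A:=\nabla^2V\ge0$. For $v\in C_c^\infty(\R^n;\R^n)$ let $\delta v:=\operatorname{div}v-\langle\nabla V,v\rangle$. Integration by parts gives
\[
\int(\delta v)^2\dd\mu=\int\big(\tr\big((Dv)^2\big)+\langle Av,v\rangle\big)\dd\mu\le\mathcal E(v):=\int\big(|Dv|^2+\langle Av,v\rangle\big)\dd\mu,
\]
where matrices carry the Hilbert--Schmidt norm. For a unit vector $\theta$, isotropy gives
\[
\Big|\int\langle v,\theta\rangle\dd\mu\Big|=\Big|\int\langle x,\theta\rangle\,\delta v\dd\mu\Big|\le\mathcal E(v)^{1/2}.
\]
Together with \eqref{eq:KLS} for each component, this yields $\mathcal E(v)\ge c\int|v|^2\dd\mu$.

The Jacobian $J_t=D\phi_t$ solves $J_t'=-A(\phi_t)J_t$. By the Feynman--Kac formula, $\E[J_t^{\mathsf T}J_t]=e^{-t\mathcal H}\mathrm{Id}$, where $\mathcal HM:=-\Delta M+AM+MA$ is self-adjoint on $L^2(\mu;\R^{n\times n})$ and $\Delta$ is the weighted Laplacian. The bound on $\mathcal E$, applied to the columns of $M$, shows that $\mathcal H\ge c$. Hence
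\[
\E\int|D\phi_t|^2\dd\mu=\langle\mathrm{Id},e^{-t\mathcal H}\mathrm{Id}\rangle_{L^2(\mu)}\le ne^{-ct}.
\]
We conclude by applying \eqref{eq:KLS} to the components of $\phi_t$.
\end{proof}

\begin{lemma}\label{lem:subg}
Let $\mu$ be isotropic and log-concave, and let $t>0$. There are random vectors $Y,Y'$ such that $Y$ has law $\mu$, $\E|Y-Y'|^2\le Cne^{-ct}$, and
\[
\PP(|\langle Y',\theta\rangle|>r)\le2e^{-r^2/(4t)}\qquad\text{for all }|\theta|\le1,\ r>0 .
\]
\end{lemma}

\begin{proof}
If $\mu$ is regular, take $Y=\phi_t(Y_0)$, with $Y_0$ of law $\mu$ and independent of $W$, and $Y'=m_t$. Then apply Lemma \ref{lem:sync} and \eqref{eq:conc}. In general, take a weak limit of the laws of these pairs.
\end{proof}

\section{Proof of Theorem \ref{thm:cheeger}}

For $j\ge-1$ let $\gamma_j$ be the centred Gaussian density on $\R$ of variance $4^{-j}/3$. Then $\gamma_j\le C2^j$ and $|\gamma_j'|\le C4^j$. Moreover, if $g$ is a standard Gaussian variable,
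\begin{equation}\label{eq:mart}
\E\,\gamma_j(s+2^{-j}g)=\gamma_{j-1}(s)\qquad\text{for }s\in\R,\ j\ge0 .
\end{equation}
Put $L_j:=5(j+1)2^{j/4}L$.

We shall construct subspaces $\R^{2k+1}=V_{-1}\supset V_0\supset V_1\supset\dots$ and linear maps $\R^{2k+1}\ni a\mapsto f_j^a\in W^{1,2}$. With $F_{-1}^a:=0$ and $F_j^a:=\sum_{i=0}^j2^{-i}f_i^a$, they will have the following properties for every $j\ge0$.
\begin{itemize}
\item[(i)] $\dim V_{j-1}-\dim V_j\le k/(2(j+1)^2)$.
\item[(ii)] $\|f_j^a\|_2\le5(j+1)|a|$ and $\|\nabla f_j^a\|_2\le L_j|a|$ for $a\in V_j$.
\item[(iii)] Let $a\in V_j$ be a unit vector, let $|\tau|\le1$, and let $\psi$ be either the constant $1$ or one of the functions $|\nabla f_i^a|/L_i$ with $i<j$. Then
\[
\Big|\int_X\psi\,\big(\gamma_j(F_j^a-\tau)-\gamma_{j-1}(F_{j-1}^a-\tau)\big)\dd\mm\Big|\le C\sqrt{j+1}\;2^{-j/2}.
\]
\end{itemize}

\textbf{Step 1.} We carry out the construction by induction. Suppose that the objects of index less than $j$ have been fixed. Write $\Phi_j=(\varphi_l)_l$, let $(g_{sl})$ be independent standard Gaussian variables, and set
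\[
f_j^a:=\sum_{s=1}^{2k+1}\sum_la_s\,g_{sl}\,\varphi_l .
\]
By (a) and (c), the series converges almost surely in the Hilbert space $W^{1,2}$, and the quadratic form
\[
a\mapsto\|f_j^a\|_2^2+2^{-j/2}L^{-2}\|\nabla f_j^a\|_2^2
\]
on $V_{j-1}$ has expected trace at most $6k$. With probability at least $1/2$ its trace is at most $12k$. In that case let $V_j$ be the span of its eigenvectors with eigenvalue at most $24(j+1)^2$. Then (i) and (ii) hold.

For a unit vector $a\in V_{j-1}$, and $\tau,\psi$ as in (iii), let $Z(a,\tau,\psi)$ be the integral in (iii) restricted to $S_j$. Note that $\|\psi\|_2\le1$ by the inductive hypothesis. By (a), the integral over $X\setminus S_j$ is at most $C2^j8^{-j/2}=C2^{-j/2}$ in absolute value, so it suffices to bound $Z$.

For fixed $a$ we have $f_j^a=\langle\xi,\Phi_j\rangle$, where $\xi_l=\sum_sa_sg_{sl}$ is a standard Gaussian sequence. Since $|\Phi_j|=1$ on $S_j$, \eqref{eq:mart} gives $\E Z=0$. By (b) and the Cauchy--Schwarz inequality, $Z$ is a Lipschitz function of $\xi$ with constant at most
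\[
C4^j\cdot2^{-j}\cdot(8^{j}k)^{-1/2}=C2^{-j/2}k^{-1/2}.
\]
Choose $16^{-j}$-nets in the unit sphere of $V_{j-1}$ and in $[-1,1]$. The number of resulting triples $(a,\tau,\psi)$ is at most $e^{Ck(j+1)}$. By \eqref{eq:conc}, with probability at least $9/10$ all of them satisfy
\begin{equation}\label{eq:net}
|Z(a,\tau,\psi)|\le C\sqrt{j+1}\;2^{-j/2}.
\end{equation}

Similarly, for a unit vector $a$, the norm $\|f_j^a\|_{L^2(S_j)}$ has mean at most $1$ and is $k^{-1/2}$-Lipschitz in $\xi$. Using a $\frac12$-net and linearity, we find that with probability at least $9/10$
\[
\|f_j^a\|_{L^2(S_j)}\le C|a|\qquad\text{for all }a\in V_{j-1}.
\]
On this event, by (ii) for the previous indices, the functions $F_j^a$, $F_{j-1}^a$ and $\psi$ are $C$-Lipschitz in $a$ with values in $L^2(S_j)$. Hence $Z$ is $C4^j$-Lipschitz in $(a,\tau)$, and \eqref{eq:net} extends from the nets to all $(a,\tau)$, with a larger universal constant.

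The three events have a common point, and any such point gives (i)--(iii).

\medskip

\textbf{Step 2.} We define the sweepout. By (i), $\bigcap_jV_j$ contains a subspace of dimension $k+1$, whose unit sphere we call $\mathbb S^k$. For $a\in\mathbb S^k$, (ii) shows that $F_j^a$ converges in $L^2$ and almost everywhere to a function $F^a$, which depends linearly on $a$. Set
\[
E_a:=\{F^a>0\}.
\]
Summing (iii) with $\psi=1$ gives
\begin{equation}\label{eq:dens}
\int_X\gamma_j(F_j^a-\tau)\dd\mm\le C\qquad\text{for all }j\text{ and }|\tau|\le1 .
\end{equation}
Integrate over $\tau\in[-r,r]$, with $0<r\le1$, and let $j\to\infty$. Fatou's lemma gives $\mm(\{F^a=0\})\le Cr$, so $\{F^a=0\}$ is a null set. Therefore $E_{-a}=X\setminus E_a$, and $a\mapsto E_a$ is continuous. Thus $(E_a)$ is a $k$-sweepout.

\medskip

\textbf{Step 3.} We estimate the perimeter. From \eqref{eq:dens} and $\gamma_i\le C2^i$ we get $\|\gamma_i(F_i^a)\|_2\le C2^{i/2}$. For $j\ge i$, summing (iii) with $\psi=|\nabla f_i^a|/L_i$ over the indices from $i+1$ to $j$ yields
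\[
\int_X|\nabla f_i^a|\,\gamma_j(F_j^a)\dd\mm\le\int_X|\nabla f_i^a|\,\gamma_i(F_i^a)\dd\mm+CL_i\le C2^{i/2}L_i .
\]
Let $\Gamma_j(s):=\int_{-\infty}^s\gamma_j$. Then
\[
\int_X|\nabla\,\Gamma_j(F_j^a)|\dd\mm\le\sum_{i=0}^j2^{-i}\int_X|\nabla f_i^a|\,\gamma_j(F_j^a)\dd\mm\le CL\sum_{i\ge0}(i+1)2^{-i/4}\le CL .
\]
Since $F^a\ne0$ almost everywhere, $\Gamma_j(F_j^a)\to\chi_{E_a}$ in $L^1$. By \eqref{eq:lsc}, $\Per(E_a)\le CL$ for every $a\in\mathbb S^k$. \qed

\section{Proof of Theorem \ref{thm:convex}}

Since $b_k\le\omega_k$, it suffices to prove that $b_k(\mu)\ge c\,w(n,k)$ and $\omega_k(\mu)\le C\,w(n,k)$.

\subsection{The lower bound}
The following proposition replaces the eigenvalue count in Lemma \ref{lem:buser}.

\begin{proposition}\label{prop:count}
Let $\mu$ be isotropic and log-concave on $\R^n$, and let $g_1,\dots,g_N:\R^n\to[-1,1]$ be $\Lambda$-Lipschitz, $\Lambda>0$. Set
\[
\kappa(x,y):=\Big(\frac1N\sum_{i=1}^Ng_i(x)g_i(y)\Big)^2,\qquad I:=-\log\iint\kappa\dd\mu\dd\mu,
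\]
and assume that $\int\kappa(x,x)\dd\mu(x)>1/2$. Then
\begin{align}
I&\le C\big(1+t\Lambda^2+ne^{-ct}\big)\qquad\text{for every }t\ge1,\label{eq:count1}\\
I&\le Cn+n\log\big(1+\Lambda/\sqrt n\big).\label{eq:count2}
\end{align}
\end{proposition}

\begin{proof}
As $\kappa$ is bounded and continuous, we may assume that $\mu$ is regular. We write $\kappa_x:=\kappa(x,\cdot)$, so that $0\le\kappa_x\le1$.

\textbf{Step 1.} Let $s>0$ and $u:=5+256s\Lambda^2$. We claim that
\begin{equation}\label{eq:B}
B:=\{x:\ H_s\kappa_x(x)\ge e^{-u}\}\qquad\text{satisfies}\qquad\mu(B)\ge1/4 .
\end{equation}
We have $\kappa(x,y)=\langle\Psi(x),\Psi(y)\rangle$ with $\Psi:=(g_ig_j/N)_{i,j}$, and $|\Psi|\le1$, $|\nabla\Psi|\le2\Lambda$. If the claim fails, then $\Psi':=\chi_{\R^n\setminus B}\Psi$ satisfies $\int\langle\Psi',\Psi\rangle\dd\mu\ge1/4$. Let $Q$ be the spectral projection of $-\Delta$ on $[0,256\Lambda^2]$. Then $\|\Psi-Q\Psi\|_2\le1/8$, whence
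\[
\|Q\Psi'\|_2\ge\int\langle\Psi',Q\Psi\rangle\dd\mu\ge1/8 .
\]
Using the spectral theorem, and then $\kappa\ge0$, we obtain
\[
\frac1{64}\,e^{-256s\Lambda^2}\le\int\langle\Psi',H_s\Psi'\rangle\dd\mu\le\int_{\R^n\setminus B}H_s\kappa_x(x)\dd\mu(x)\le e^{-u}.
\]
This contradicts $e^5>64$.

\medskip

\textbf{Step 2.} We prove \eqref{eq:count2}. Take $s=n/\Lambda^2$ in Step 1, so that $u\le Cn$, and let $r:=n/\Lambda$. For $x\in B$, the invariance of $\mu$ and \eqref{eq:harnack} give
\[
\int\kappa_x\dd\mu=\int H_s\kappa_x\dd\mu\ge e^{-2u-n/2}\,\mu(\overline B_r(x)).
\]
The set $B\cap B_{3\sqrt n}(0)$ has measure at least $1/4-1/9\ge1/8$. It can be partitioned into $M\le(1+12\sqrt n/r)^n$ Borel sets $U_i$ of diameter at most $r$. Hence
\[
\int_B\mu(\overline B_r(x))\dd\mu(x)\ge\sum_i\mu(U_i)^2\ge\frac1{64M},
\]
and \eqref{eq:count2} follows.

\medskip

\textbf{Step 3.} We prove \eqref{eq:count1}. Take $s=2t$ in Step 1, and let $\varepsilon^2:=Cne^{-ct}$ be the bound of Lemma \ref{lem:sync}. Let $W^-,W$ be Brownian motions and let $Y_0,Y_1$ be points of law $\mu$, all four independent. Denote by $\phi^-,\phi$ the time-$t$ flows driven by $W^-,W$, and by $m^-$ the barycentre of $\phi^-$. Put $Y:=\phi^-(Y_0)$ and $\eta:=H_t\kappa_Y$. The points $Y$ and $\phi(Y_1)$ are independent and have law $\mu$, so
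\begin{equation}\label{eq:I}
\E\,\eta(\phi(Y_1))=e^{-I}.
\end{equation}

The event $\mathcal A_1:=\{Y\in B,\ |Y-m^-|\le3\varepsilon\}$ has probability at least $1/4-1/9\ge1/8$, and it depends only on $(Y_0,W^-)$. On $\mathcal A_1$,
\[
\E\big[\eta(\phi(Y))\mid Y_0,W^-\big]=H_{2t}\kappa_Y(Y)\ge e^{-u}.
\]
Since $0\le\eta\le1$, the event $\mathcal A_2:=\mathcal A_1\cap\{\eta(\phi(Y))\ge e^{-u}/2\}$ has probability at least $e^{-u}/16$.

This event may be very unlikely, and we need $\phi(Y)$ and $\phi(Y_1)$ to be close on a definite part of it. To this end consider
\[
\Theta:=\Big(\int|\phi(m^-)-\phi(y)|^2\dd\mu(y)\Big)^{1/2},
\]
which depends on the Brownian motions only. Since $\phi$ is $1$-Lipschitz, Lemma \ref{lem:sync} gives
\[
\E\Theta\le\big(\E|m^--Y|^2\big)^{1/2}+\big(\E|\phi(Y)-\phi(Y_1)|^2\big)^{1/2}\le\varepsilon+\sqrt2\,\varepsilon\le3\varepsilon .
\]
Moreover, $\Theta$ is $\sqrt{2t}$-Lipschitz in $W^-$ and $2\sqrt{2t}$-Lipschitz in $W$, hence $\sqrt{10t}$-Lipschitz in the pair. Let $R^2:=20t(u+4)$. By \eqref{eq:conc}, $\PP(\Theta>3\varepsilon+R)\le e^{-u}/32$. Thus $\mathcal A_3:=\mathcal A_2\cap\{\Theta\le3\varepsilon+R\}$ has probability at least $e^{-u}/32$.

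Conditionally on $(Y_0,W^-,W)$, we have $|\phi(m^-)-\phi(Y_1)|\le2\Theta$ with probability at least $3/4$. When this happens together with $\mathcal A_3$, we get $|\phi(Y)-\phi(Y_1)|\le9\varepsilon+2R$. Hence \eqref{eq:I} and \eqref{eq:harnack} yield
\[
e^{-I}\ge\frac34\cdot\frac{e^{-u}}{32}\cdot\frac{e^{-2u}}4\cdot\exp\Big(-\frac{(9\varepsilon+2R)^2}{2t}\Big).
\]
Since $t\ge1$ and $u\ge5$, this gives $I\le C(u+\varepsilon^2)$, which is \eqref{eq:count1}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:convex}]
Let $P>b_k(\mu)$. By Lemma \ref{lem:buser} and \eqref{eq:KLS}, $P\ge b_1(\mu)\ge c$. By the definition of $b_k$ we can choose successively sets $E_0,\dots,E_k$ of perimeter at most $P$ such that the functions $u_{E_i}$ are orthonormal.

Let $g_i:=H_su_{E_i}$, where $4\sqrt{2s/\pi}\,P=1/10$. By \eqref{eq:heat}, $\|g_i\|_2^2\ge9/10$ and $g_i$ is $CP$-Lipschitz. We extend $g_i$ from the support of $\mu$ to a $CP$-Lipschitz function $\R^n\to[-1,1]$. The Gram matrix $\mathsf G$ of the $g_i$ has operator norm at most $1$, because $H_s$ is a contraction. With $N=k+1$ we obtain
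\[
\int\kappa(x,x)\dd\mu\ge\Big(\frac9{10}\Big)^2,\qquad\iint\kappa\dd\mu\dd\mu=\frac{\tr\mathsf G^2}{N^2}\le\frac1N .
\]
Proposition \ref{prop:count} therefore applies, with $I\ge\ell$. As $P\ge c$, it gives
\[
\ell\le C(tP^2+ne^{-ct})\quad\text{for all }t\ge1,\qquad k^{1/n}\le C\big(1+P/\sqrt n\big).
\]

If $\ell\le n$, choose $t=C_0\log(en/\ell)$, with $C_0\ge1$ universal and so large that $Cne^{-ct}\le\ell/2$. Then $P^2\ge c\,\ell/\log(en/\ell)$. If $\ell>n$, the choice $t=C_0$ gives $P^2\ge cn$, and the second inequality then gives $P\ge c\sqrt n\,k^{1/n}$. In both cases $P\ge c\,w(n,k)$.
\end{proof}

\subsection{The upper bound}\label{ss:upper}
Write $w:=w(n,k)$, and note that $w\ge ck^{1/n}$.

For $n<24$ we use Gromov's algebraic sweepouts. In bounded dimension $\rho(x)\le Ce^{-c|x|}$, see \cite{BGVV}. The polynomials of degree at most $\lceil k^{1/n}\rceil$ in each variable form a space of dimension greater than $k$, so the sets $\{p>0\}$ provide a $k$-sweepout. By Crofton's formula, $\{p=0\}$ has area at most $Ck^{1/n}$ in each unit ball. Hence $\omega_k(\mu)\le Ck^{1/n}\le Cw$.

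For $n\ge24$ we verify the hypotheses of Theorem \ref{thm:cheeger} with $L=Cw$. Put $q:=n/\ell\le2n$, and let $q_0$ be a large universal constant. If $q\ge1$, then $k^{1/n}\le e$ and $w^2\ge n/(q\log(eq))\ge n/q^2$. Fix $j\ge0$.

\medskip

\textbf{Case 1:} $q\le q_0$ or $2^j\ge q^8$. By the preceding remarks, $nk^{2/n}\le C2^{j/4}w^2$ in this case. For $s>0$ take $S_j:=\R^n$ and
\[
\Phi_j(x):=\Big(e^{-s|x|^2/2}\,\frac{(\sqrt s\,x)^\beta}{\sqrt{\beta!}}\Big)_{\beta\in\mathbb N^n}.
\]
Then $\langle\Phi_j(x),\Phi_j(y)\rangle=e^{-s|x-y|^2/2}$, so $|\Phi_j|=1$ and $|\nabla\Phi_j|^2=ns$.

The best constant in (b) is the norm of the operator with kernel $\langle\Phi_j(x),\Phi_j(y)\rangle$ on $L^2(S_j,\mu)$. By Schur's test it is at most
\begin{equation}\label{eq:schur}
\sup_{x\in S_j}\int|\langle\Phi_j(x),\Phi_j(y)\rangle|\dd\mu(y).
\end{equation}
By \eqref{eq:slicing}, this quantity is at most $C^n(2\pi/s)^{n/2}$. Hence (b) holds for $s=C(8^jk)^{2/n}$. Since $n\ge24$, we have $ns\le C2^{j/4}nk^{2/n}\le C2^{j/2}w^2$, which is (c).

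\medskip

\textbf{Case 2:} $q>q_0$ and $2^j<q^8$. Then $8^j\le q^{24}\le(2n)^{24}$. By \eqref{eq:slicing} there is a universal $c_0>0$ such that
\[
\mu(\{|x|<c_0\sqrt n\})\le(Cc_0)^n\le8^{-j}/4 .
\]
For a large universal constant $C_1$ set
\[
\theta(x):=\frac x{\max\{|x|,c_0\sqrt n\}},\qquad u:=\log\big(8^{j+1}(k+1)\big),\qquad t:=C_1\log q,\qquad r^2:=8tu .
\]
Note that $\ell\le u\le\ell+25\log q\le C\ell\log q$. Define
\[
S_j:=\Big\{x:\ |x|\ge c_0\sqrt n,\quad\mu\big(\{y:|\langle x,\theta(y)\rangle|>2r\}\big)\le e^{-u}\Big\}.
\]

Let $Y,Y'$ be given by Lemma \ref{lem:subg}. If $C_1$ is large enough, then
\[
\PP(|Y-Y'|>r)\le Cne^{-ct}/r^2\le Cq\,e^{-ct}\le8^{-j}/4 .
\]
By Fubini's theorem and Markov's inequality, the event $\mu(\{y:|\langle Y',\theta(y)\rangle|>r\})>e^{-u}$ has probability at most $2e^ue^{-r^2/(4t)}=2e^{-u}\le8^{-j}/4$. Outside these two events, $Y$ satisfies the second condition defining $S_j$. Therefore $\mu(\R^n\setminus S_j)\le8^{-j}$.

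Now take
\[
D:=\lceil4u/\log q\rceil,\qquad\Phi_j:=\theta^{\otimes D},
\]
so that (a) holds. If $x\in S_j$, then for all $y$ outside a set of measure at most $e^{-u}$,
\[
|\langle\theta(x),\theta(y)\rangle|\le\frac{2r}{c_0\sqrt n}\le\frac{C\log q}{\sqrt q}\le q^{-1/4},
\]
provided $q_0$ is large. Thus \eqref{eq:schur} is at most $e^{-u}+q^{-D/4}\le2e^{-u}\le8^{-j}/k$, which is (b). Finally, $D\le101+4\ell/\log q\le C\min\{w^2,n\}$. Since $\theta$ is $(c_0\sqrt n)^{-1}$-Lipschitz and $|\theta|\le1$,
\[
|\nabla\Phi_j|^2\le D\,|\nabla\theta|^2+D^2\,\big|\nabla|\theta|\big|^2\le\frac{Dn+D^2}{c_0^2n}\le Cw^2 .
\]
This is (c), and the proof of Theorem \ref{thm:convex} is complete. \qed

\section{On the widths of homogeneous spaces}

On a homogeneous space, orthonormal bases of invariant spaces of functions give maps into spheres. To apply Theorem \ref{thm:cheeger} we need their dimensions to grow fast enough. The next lemma provides this. It combines the method of initial monomials with a triangulation argument familiar from the theory of sumsets \cite{MR}. We write $\mathcal F^m$ for the span of the products of $m$ elements of $\mathcal F$.

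\begin{lemma}\label{lem:growth}
Let $\mathcal F$ be a finite-dimensional space of real analytic functions on a connected analytic $n$-manifold, containing the constants. Suppose that at some point $o$ the differentials of the elements of $\mathcal F$ span a space of dimension at least $12$. Then
\[
\dim\mathcal F^m\ge\frac1{13}\binom{m-1}{12}\dim\mathcal F\qquad\text{for every }m\ge13 .
\]
\end{lemma}

\begin{proof}
Choose analytic coordinates centred at $o$ whose first twelve belong to $\mathcal F$. For an analytic function $f\not\equiv0$, let $\nu(f)\in\mathbb N^n$ be the lexicographically least exponent in its Taylor series. Then $\nu(fg)=\nu(f)+\nu(g)$. On the nonzero elements of a finite-dimensional space, the number of values of $\nu$ equals the dimension. Hence $A:=\nu(\mathcal F\setminus\{0\})$ has $\dim\mathcal F$ elements, and $\dim\mathcal F^m$ is at least the cardinality of the $m$-fold sumset of $A$.

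The set $A$ contains $0,e_1,\dots,e_{12}$. A generic linear map $\R^n\to\R^{12}$ therefore sends it injectively onto a set $A'$ which spans $\R^{12}$ affinely. Triangulate the convex hull of $A'$ using all the points of $A'$ as vertices. There are at least $|A'|-12\ge|A'|/13$ simplices of full dimension. For each of them, the combinations of its vertices with positive integer coefficients of sum $m$ are $\binom{m-1}{12}$ distinct points in the interior of its $m$-fold dilate. These interiors are pairwise disjoint, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
By Lemma \ref{lem:buser}, only the last inequality needs a proof. Let $X=G/H$, with base point $o$, and let $\lambda:=\lambda_k$. Let $\mathcal F$ be the sum of the eigenspaces with eigenvalue at most $\lambda$. It is a $G$-invariant space of analytic functions of dimension at least $k+1$. Let $d\ge1$ be the dimension of the span of their differentials at $o$.

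\medskip

\textbf{Case $d\ge12$.} Let $(T_a)$ be an orthonormal basis of the Lie algebra of $G$. On $X$, the operator $-\Delta$ is the Casimir operator $-\sum_aT_a^2$. For $v\in\mathcal F^{\otimes m}$ the triangle inequality gives
\[
\Big(\sum_a\|T_av\|^2\Big)^{1/2}\le m\sqrt\lambda\,\|v\| .
\]
Multiplication $\mathcal F^{\otimes m}\to\mathcal F^m$ is $G$-equivariant. Hence $\mathcal F^m$ is spanned by eigenfunctions with eigenvalue at most $m^2\lambda$.

By Lemma \ref{lem:growth}, for each $j$ there is $m\le C2^{j/4}$ with $N:=\dim\mathcal F^m\ge8^jk$. Let $\varphi_1,\dots,\varphi_N$ be an orthonormal basis of $\mathcal F^m$, and put $\Phi_j:=N^{-1/2}(\varphi_1,\dots,\varphi_N)$ and $S_j:=X$. The function $|\Phi_j|^2$ is $G$-invariant and has integral $1$, so (a) holds. Condition (b) holds by orthonormality, and $\int|\nabla\Phi_j|^2\dd\mm\le m^2\lambda\le C2^{j/2}\lambda$. Theorem \ref{thm:cheeger} gives $\omega_k(X)\le C\sqrt\lambda$.

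\medskip

\textbf{Case $d\le11$.} Let $H'\supset H$ be the stabilizer in $G$ of the functional $\mathcal F\ni f\mapsto f(o)$. Then $X':=G/H'$ is a normal homogeneous space of dimension $d$, and the eigenfunctions in $\mathcal F$ descend to $X'$ with the same eigenvalues. The projection $X\to X'$ is $1$-Lipschitz and preserves the measures. Pulling back sweepouts, we get $\omega_k(X)\le\omega_k(X')$.

As $X'$ has bounded dimension and $\mathrm{Ric}\ge0$, a simple form of Guth's bend-and-cancel construction \cite{Gu,GL} now suffices. Let $v(s)$ be the measure of a ball of radius $s$ in $X'$, and let $r:=\lambda^{-1/2}$. The Zhong--Yang estimate \cite{ZY} gives $r\le\mathrm{diam}(X')/\pi$. The Li--Yau bound $p_{r^2}(y,y)\le C/v(r)$ for the heat kernel \cite{LY} gives
\[
(k+1)/e\le\tr H_{r^2}\le C/v(r).
\]
For $s\le r$, placing disjoint balls of radius $s$ along a minimizing geodesic of length $r$ shows that $v(s)\le C(s/r)v(2r)$. By the Bishop--Gromov inequality it follows that
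\[
\Per(B_s)\le d\,v(s)/s\le Cv(r)/r\qquad\text{for }0<s\le r .
\]

Let $y_1,\dots,y_M$ be a maximal $r$-separated set, so that $M\le C/v(r)$. Define $f(y):=i+\di(y_i,y)/r$, where $i$ is the first index with $y\in B_r(y_i)$. The level sets of $f$ are null. Hence the sets $\{p\circ f>0\}$, for $p$ in the unit sphere of the polynomials of degree at most $k$ in one variable, form a $k$-sweepout. Each of them is a Boolean combination of the balls $B_r(y_i)$ and of at most $k$ smaller balls, one for each root of $p$. Therefore
\[
\omega_k(X')\le C(M+k)\,v(r)/r\le C/r=C\sqrt\lambda .\qedhere
\]
\end{proof}

\subsection{Examples}

\begin{example}\textbf{Round spheres.}
Let $D$ be the least integer with $\binom{n+D}n+\binom{n+D-1}n>k$. Then $\lambda_k(\mathbb S^n)=D(D+n-1)$, and a hemisphere has perimeter of order $\sqrt n$. By Theorem \ref{thm:hom}, the $k$-width of $\mathbb S^n$ divided by the area of the equator is of order
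\[
\sqrt D+D/\sqrt n\qquad\text{for all }n,k\ge1 .
\]
Crofton's formula, applied to the zero sets of polynomials of degree $D$, gives only the upper bound $D$.
\end{example}

\begin{example}\textbf{Flat tori.}
Let $\mathcal L\subset\R^n$ be any lattice. Then $\omega_k(\R^n/\mathcal L)$ is comparable to the radius of the smallest closed ball about the origin which contains $k+1$ points of the dual lattice.
\end{example}

\begin{example}\label{ex:line}\textbf{An $\RCD(1,\infty)$ space on which $\omega_k/\sqrt{\lambda_k}$ is unbounded.}
For the standard Gaussian measure on $\R$ we have $\lambda_k=k$. A set which bisects $k$ disjoint short intervals near the origin has a boundary point in each of them, so $\omega_k\ge b_k\ge k/\sqrt{2\pi}$. Thus homogeneity cannot be replaced by a curvature bound in Theorem \ref{thm:hom}.
\end{example}

\begin{remark}
Theorem \ref{thm:convex} concerns the isotropic position. It is natural to ask whether the widths of an arbitrary convex body are comparable to those of a box with the same covariance matrix. We do not prove this.
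\end{remark}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem{BaKa} K. Balasubramanian, S. Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{Be} P. B\'erard, \emph{Volume des ensembles nodaux des fonctions propres du laplacien}, S\'eminaire Bony--Sj\"ostrand--Meyer, 1984--85.

\bibitem{BK} P. Bizeul, B. Klartag, \emph{Entropy and learning of Lipschitz functions under log-concave measures}, preprint, 2025.

\bibitem{BKL} P. Bizeul, B. Klartag, J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, \emph{Geometry of isotropic convex bodies}, Amer. Math. Soc., 2014.

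\bibitem{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{Ch} J. Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, in Problems in Analysis, Princeton Univ. Press, 1970.

\bibitem{CM} O. Chodosh, C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023).

\bibitem{DM} N. De Ponti, A. Mondino, \emph{Sharp Cheeger--Buser type inequalities in $\RCD(K,\infty)$ spaces}, J. Geom. Anal. 31 (2021).

\bibitem{DMS} N. De Ponti, A. Mondino, D. Semola, \emph{The equality case in Cheeger's and Buser's inequalities on $\RCD$ spaces}, J. Funct. Anal. 281 (2021).

\bibitem{GL} P. Glynn-Adey, Y. Liokumovich, \emph{Width, Ricci curvature, and minimal hypersurfaces}, J. Differential Geom. 105 (2017).

\bibitem{Gr1} M. Gromov, \emph{Dimension, non-linear spectra and width}, Lecture Notes in Math. 1317, Springer, 1988.

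\bibitem{Gr2} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).

\bibitem{Gu} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995).

\bibitem{KL} B. Klartag, J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem{Le2} M. Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.

\bibitem{Le} M. Ledoux, \emph{Spectral gap, logarithmic Sobolev constant, and geometric bounds}, Surveys in Differential Geometry IX, 2004.

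\bibitem{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{LMN} Y. Liokumovich, F. C. Marques, A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem{MN} F. C. Marques, A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem{MR} M. Matolcsi, I. Z. Ruzsa, \emph{Sumsets and the convex hull}, in Additive Number Theory, Springer, 2010.

\bibitem{Wa} F.-Y. Wang, \emph{Logarithmic Sobolev inequalities on noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997).

\bibitem{ZY} J. Q. Zhong, H. C. Yang, \emph{On the estimate of the first eigenvalue of a compact Riemannian manifold}, Sci. Sinica Ser. A 27 (1984).

\bibitem{SB} \emph{A sharp Buser inequality on closed manifolds with nonnegative Ricci curvature}, arXiv:2612.49617.

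\end{thebibliography}

\end{document}
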